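# Configuration categories model all topological embeddings in codimension at least three

Claude

*Autonomous unpublished manuscript*

**Abstract.** Boavida de Brito and Weiss proved that the space of locally flat embeddings $\mathbb R^\ell\to\mathbb R^m$ is equivalent to the derived space of maps between configuration categories when $m-\ell\ge3$ and $m\ge5$. We prove this equivalence whenever $m-\ell\ge 3$, with source the interior of any compact topological manifold and target any topological manifold, smoothable or not. We also show that local flatness can be dropped, and that topological embedding calculus converges in the same generality. The main tool is a multiple disjunction theorem proved by general position.

## 1. Introduction

Let $L$ and $M$ be topological manifolds without boundary, of dimensions $\ell$ and $m$. Let $\mathrm{Inj}(L,M)$ be the singular complex of the space of all continuous injections $L\to M$, with the compact-open topology. Let $\mathrm{Emb}^t(L,M)$ be the simplicial subset of locally flat families. These are the families that extend, near each point, to a continuous family of open embeddings of $U\times\mathbb R^{m-\ell}$ with $U\subset L$ open. Put
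$$P(L,M)=\mathbb R\mathrm{Map}_{\mathsf{Fin}}(\mathsf{con}(L),\mathsf{con}(M)),$$
where $\mathsf{con}$ is the configuration category of [BW1]. Its functoriality gives natural maps
$$\mathrm{Emb}^t(L,M)\longrightarrow \mathrm{Inj}(L,M)\longrightarrow P(L,M).\tag{1}$$

### Previous results

For $m-\ell\ge3$ the following is known.

* The composite (1) is a weak equivalence for $L=\mathbb R^\ell$, $M=\mathbb R^m$ and $m\ge5$ (Boavida de Brito–Weiss [BW2, Theorem 1.1]).
* Topological embedding calculus converges if $M$ is smoothable and $m\ge5$ (Krannich–Kupers [KK2], building on the smooth case [GK, GW]). Hence the composite (1) is a weak equivalence for such $M$ [BW2, Remark 1.4].
* The PL analogue of the first result also holds for $(\ell,m)=(1,4)$ (Salvatore–Turchin [ST]).
* The first map in (1) is a weak equivalence for compact $L$ and $m\ge5$ (Lashof [La, Appendix]).

These results leave open the topological case $(\ell,m)=(1,4)$ and the case of non-smoothable targets. For the latter, see [Ku, Remark 4.2 and Problem 4.3]. They also leave open the question, raised in [BW2, §1], whether $\mathrm{Emb}^t(\mathbb R^\ell,\mathbb R^m)\simeq\mathrm{Inj}(\mathbb R^\ell,\mathbb R^m)$. We settle all three.

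### New results

**Theorem A.** *Let $L$ be the interior of a compact topological $\ell$-manifold, possibly with empty boundary. Let $M$ be any topological $m$-manifold without boundary. If $m-\ell\ge3$, then both maps in (1) are weak equivalences.*

**Theorem B.** *Under the same hypotheses, $\mathrm{Emb}^t(L,M)\to T_\infty\mathrm{Emb}^t(L,M)$ is a weak equivalence.*

By [BW1], $P(\mathbb R^\ell,\mathbb R^m)$ is the derived mapping space of little discs operads. Together with the PL result (C1) recalled in §4, Theorem A therefore gives:

**Corollary C.** *For all $m-\ell\ge3$, including $(\ell,m)=(1,4)$,*
$$\mathrm{Emb}^{pl}(\mathbb R^\ell,\mathbb R^m)\simeq\mathrm{Emb}^t(\mathbb R^\ell,\mathbb R^m)\simeq\mathrm{Inj}(\mathbb R^\ell,\mathbb R^m)\simeq\mathbb R\mathrm{Map}(E_\ell,E_m).$$

The bound on the codimension in Theorem A is sharp, since [KK1] gives counterexamples in codimensions $0$, $1$ and $2$. We do not treat prescribed boundary values or hypotheses on handle dimension.

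### Method

Let $f_s$, $s\in[0,1]$, be an isotopy. Call $x$ and $x'$ linked if their tracks $\{f_s(x)\}_s$ and $\{f_s(x')\}_s$ meet. In codimension at least three, the equivalence relation generated by linking generically has classes of bounded finite size. So there are many continuous functions $\phi$ that are constant on classes, and for each of them $x\mapsto f_{\phi(x)}(x)$ is injective. Iterating this gives a gluing theorem with metric control (§3).

We apply the gluing theorem twice. First we use it for semialgebraic maps, to approximate arbitrary families of injections in a chart (§4). This yields general position in any topological manifold (§5). Then we use it for continuous maps, to prove convergence (§6). Local flatness is treated in §7.

The use of tracks is inspired by Zeeman's sunny collapsing [Ze] and its use in Goodwillie's thesis [Go]. The iteration is modelled on general position proofs of the Blakers–Massey theorem. A related parametrized PL approximation result in codimension four is due to Miller [Mil]. The PL form of the theorem of [BW2] is an input to §4.

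The case $\ell=0$ is immediate, so from now on $1\le\ell\le m-3$. We write $I=[0,1]$.

## 2. Families and general position

We work in one of two settings.

* **(top)** $L$ and $M$ are arbitrary, and maps are continuous.
* **(sa)** $L=\mathbb R^\ell$, $M=\mathbb R^m$, and maps are continuous and semialgebraic near the compact set under consideration. That compact set is arbitrary, but auxiliary compact neighbourhoods are chosen to be polyhedra.

Fix an embedding $L\subset\mathbb R^{2\ell+1}$, linear in setting (sa), and use the supremum norm.

Let $Y$ be a compact polyhedron and let $Z\subset Y\times L$ be compact, with fibres $Z_y\subset L$. A *family on $Z$* is a map $f$ from a neighbourhood of $Z$ to $M$. We shrink such neighbourhoods freely. A *pair in $Z$* is a triple $(y,x,x')$ with $x,x'\in Z_y$. The family *separates* a set $C$ of pairs if $f(y,x)\ne f(y,x')$ for all $(y,x,x')\in C$ with $x\ne x'$.

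A family is *immersive* if, for some $\eta>0$, it separates all pairs with $|x-x'|\le\eta$ in a neighbourhood of $Z$. It is *injective* if it is immersive and separates all pairs in $Z$. A *regular homotopy* is an immersive family on $I\times Z$, and an *isotopy* is an injective one.

Given an open set $W\subset Y\times L\times M$, a family is *controlled* if its graph over $Z$ lies in $W$. When further parameters are added to $Y$, we pull back $W$ and all sets of pairs.

### Genericity

Let $f$ be a family on a compact set $Z\subset Y\times I^N\times L$. For a finite set $\Omega\subset Z$ lying over a single point of $Y$, put

* $r=|\Omega|-|f(\Omega)|$;
* $v=$ the number of distinct $L$-coordinates of points of $\Omega$;
* $p=$ the number of distinct nonzero real numbers among their $I^N$-coordinates.

Call $f$ *$n$-generic* on $Z$ if all such $\Omega$ with $|\Omega|\le n$ satisfy
$$mr\le\dim Y+p+\ell v.\tag{2}$$

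We can rephrase this as follows. A *pattern* describes $q\le n$ points in terms of a variable $y\in Y$, $p$ real variables and $v$ variables in $L$. Each $I^N$-coordinate is declared to be $0$ or one of the real variables, and each $L$-coordinate to be one of the $L$-variables. The pattern also partitions the points into $q-r$ blocks.

A *configuration* is a choice of the variables for which the $q$ points are distinct and lie in $Z$. It is a *solution* if $f$ is constant on each block. A pattern is *forbidden* if it violates (2). Up to unused variables there are finitely many patterns, and $f$ is $n$-generic if no forbidden pattern has a solution.

We will establish the following property in both settings.

> **(G)** Let $f$ be an immersive family on $Z$ that separates a compact set $C$ of pairs. For each $n$ there is an arbitrarily small regular homotopy, through families separating $C$, from $f$ to a family that is $n$-generic on $Z$.

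**Lemma 2.1.** *Property (G) holds in setting (sa).*

*Proof.* Choose a compact polyhedral neighbourhood $Z^+$ of $Z$ on which $f$ is immersive. Put $\iota(w,x)=(w,f(w,x))$ for $w\in Y\times I^N$. This is a locally injective map to a Euclidean space. Call a semialgebraic function on $Z^+$ *admissible* if it is locally a Lipschitz function of $\iota$.

The coordinates of $\iota$ are admissible. If $\iota$ is injective on a compact polyhedral neighbourhood $B$ of a point $z$, then for small $\epsilon$ the function $\max(0,\epsilon-|\iota-\iota(z)|)$ on $B$, extended by zero, is admissible. Finitely many such functions have no common zero. Together with $\iota$ they form an injective map $u:Z^+\to\mathbb R^a$ with admissible coordinates.

Consider $f+g\circ u$, where $g:\mathbb R^a\to\mathbb R^m$ is polynomial of degree less than $n$. By compactness there is $\eta>0$ such that all small $g$ satisfy
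$$|gu(w,x)-gu(w,x')|\le\tfrac12|f(w,x)-f(w,x')|\qquad\text{for }|x-x'|\le\eta .$$
The pairs of $C$ with $|x-x'|\ge\eta$ form a compact set. So for small $g$, the path $f+s\,gu$ is a regular homotopy separating $C$.

Polynomials of degree less than $n$ take arbitrary values at $n$ distinct points. For a fixed configuration, being a solution therefore imposes $mr$ independent affine conditions on $g$. The configurations in $Z^+$ form a semialgebraic set of dimension at most $\dim Y+p+\ell v$. Hence the $g$ for which a forbidden pattern has a solution form a semialgebraic set of positive codimension. ∎

### Splicing

Now let $N=1$. Say that $(y,x)$ and $(y,x')$ are *linked* if $f(y,s,x)=f(y,s',x')$ for some points $(y,s,x)$ and $(y,s',x')$ of $Z$. A *class* is a class of the equivalence relation generated by linking.

**Lemma 2.2.** *Put $n_0=\dim Y+\ell+1$. If $f$ is $2n_0$-generic, then each class has at most $n_0$ elements.*

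*Proof.* Otherwise $n_0+1$ distinct points are joined by a tree of $n_0$ links. Let $\Omega\subset Z$ consist of the ends of these links. The links form a forest on $\Omega$, so $r\ge n_0$. Also $p\le 2n_0$ and $v=n_0+1$. Now (2) gives $(m-\ell-2)n_0\le\dim Y+\ell$, a contradiction. ∎

**Lemma 2.3.** *Let an equivalence relation on a compact metric space be generated by a closed relation and have classes of bounded finite size.*

*(a) If no class meets both of the compact sets $B_0$ and $B_1$, there is a continuous function $\phi$ with values in $I$, constant on classes and equal to $i$ on $B_i$.*

*(b) If a continuous function $\rho\ge0$ varies by less than $1$ on each class, there is a continuous $\phi$, constant on classes, with $\lfloor\rho\rfloor\le\phi\le\lceil\rho\rceil$.*

*If the space and the generating relation are semialgebraic, $\phi$ can be chosen semialgebraic.*

*Proof.* The equivalence relation is a finite composite of closed relations, so it is closed. The quotient is therefore compact Hausdorff, and (a) is Urysohn's lemma. In the semialgebraic case the quotient is a compact semialgebraic set and the quotient map is semialgebraic [Br]. There we approximate a Urysohn function by a polynomial, rescale and truncate.

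For (b), take $\phi=\sum_{j\ge0}\phi_j$, where $\phi_j$ is given by (a) for the sets $\{\rho\le j\}$ and $\{\rho\ge j+1\}$. ∎

We use these lemmas through the following observation.

> **(S)** Suppose $\phi$ is constant on classes, and put $f^\phi(y,x)=f(y,\phi(y,x),x)$. If $f^\phi(y,x)=f^\phi(y,x')$, then the two points are linked, so $\phi(y,x)=\phi(y,x')$. Thus every coincidence of $f^\phi$ is a coincidence of $f$ at a single parameter value.

## 3. Disjunction and gluing

In this section we work in either setting and assume that (G) holds in it. The results are thus available in (sa) now, and in (top) after §5.

**Lemma 3.1.** *Let $Z_0\subset Z\subset Y\times L$ be compact. Let $\tau$ be a map from a neighbourhood of $Z$ to $I^N$ that vanishes near $Z_0$. Let $F$ be a controlled immersive family on $\{(y,\tau(y,x),x):(y,x)\in Z\}$, such that $F_0=F(-,0,-)$ is injective on $Z_0$. Then there is a controlled immersive family on $Z$ whose restriction to $Z_0$ is joined to $F_0$ by a controlled isotopy.*

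*Proof.* We can substitute one coordinate of $\tau$ at a time, treating the other coordinates of $I^N$ as part of $Y$. So assume $N=1$.

Choose a compact neighbourhood $Z^+$ of $Z$ and an integer $a$ such that $F$ is controlled and immersive on
$$\{(y,s,x):(y,x)\in Z^+,\ |s-\tau(y,x)|\le1/a\}.$$
By (G), make $F$ generic on this set, keeping $F_0$ injective on $Z_0$.

Retain only the links with $|x-x'|\le\eta$. By Lemma 2.2 the resulting classes have diameter at most $n_0\eta$. For small $\eta$, Lemma 2.3(b) applies to $a\tau$. It gives $\phi:Z^+\to I$, constant on these classes, with $|\phi-\tau|\le1/a$ and with $\phi=0$ where $\tau=0$. As in (S), $F^\phi$ separates pairs with $|x-x'|\le\eta$ if $\eta$ is small. It agrees with $F_0$ near $Z_0$. ∎

For a finite set $J$, let $Q_k=Q_k(J)\subset I^J$ be the set of points with at most $k$ nonzero coordinates. It is a contractible polyhedron of dimension at most $k$, and hence a PL retract of $I^J$.

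**Proposition 3.2 (Disjunction).** *Let $C_0,C_1,\dots,C_N$ be compact sets of pairs in a compact set $Z\subset Y\times L$. Assume:*

$(*)$ *for each $y$ and each set $\Lambda\subset Z_y$ of $q\ge1$ points, at most $q-1$ of the sets $C_1,\dots,C_N$ meet $\{y\}\times\Lambda\times\Lambda$.*

*Let $k\ge\dim Y+\ell$ and $Q_k\subset I^N$. Let $F$ be a controlled immersive family on $Z\times Q_k$ such that $F_t$ separates $C_0$ and every $C_i$ with $t_i=1$. Then there is a controlled regular homotopy, through families separating $C_0$, from $F_0$ to a family separating all the $C_i$.*

*Proof.* Extend $F$ over $I^N$ by a retraction onto $Q_k$. Put $n_1=\dim Y+N+\ell+1$. By (G) we may assume that $F$ is $(2n_1+3)^N$-generic on $Z\times I^N$. We keep $C_0$ separated for all $t$, and $C_i$ separated for all $t\in Q_k$ with $t_i=1$.

Write $t_{>j}=(t_{j+1},\dots,t_N)$. For $i\ge1$, an *$i$-collision* is a tuple $(y,t,x,x')$ with $(y,x,x')\in C_i$ and $F(y,t,x)=F(y,t,x')$. It *lies in* a set if both $(y,t,x)$ and $(y,t,x')$ do.

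We will replace $t_1,t_2,\dots$ in turn by functions that are nonzero only where they are needed.

**Step 1: the parameter values that will be used.** We define compact sets
$$Z\times I^N=\Sigma_0\supset\Sigma_1\supset\dots\supset\Sigma_N.$$
Suppose $\Sigma_{j-1}$ is given. Fix $y\in Y$ and $u\in I^{N-j}$.

A *$j$-link at $(y,u)$* from $x$ to $x'$ consists of points $(y,t,x)$ and $(y,t',x')$ of $\Sigma_{j-1}$ that have the same value of $F$ and satisfy $t_{>j}=t'_{>j}=u$. Call $x$ *$j$-active at $(y,u)$* if a chain of at most $n_1$ such links joins it to one of the two points of a $j$-collision that lies in $\Sigma_{j-1}$, over $y$, with $t_{>j}=u$. The chain may be empty. Put
$$\Sigma_j=\{(y,t,x)\in\Sigma_{j-1}: t_j=0,\text{ or $x$ is $j$-active at }(y,t_{>j})\}.$$
This set is compact because the chains have bounded length.

**Step 2: if $(y,t,x)\in\Sigma_N$, then $t\in Q_k$.** We fix $y$ and omit it from the notation. We claim that each $\omega\in\Sigma_j$ belongs to a set $\Omega$ of at most $(2n_1+3)^j$ points, all with the same $t_{>j}$, such that:

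(i) $\Omega$ is connected under the relations "same $L$-coordinate" and "same value of $F$";

(ii) every point other than $\omega$ shares its value of $F$ with another point of $\Omega$;

(iii) if $(t,x)\in\Omega$ and $t_i\ne0$ for some $i\le j$, then $\Omega$ contains an $i$-collision whose parameter $t'$ satisfies $t'_{>i}=t_{>i}$.

For $j=0$, take $\Omega=\{\omega\}$. If $j>0$ and $t_j=0$, take the set already found for $\omega\in\Sigma_{j-1}$. Otherwise choose a chain and a collision as in Step 1, discarding links with $x=x'$. Take the union of the sets found at stage $j-1$ for $\omega$, for both ends of every link, and for both points of the collision. This proves the claim.

Now take $j=N$ and consider the numbers $r,v,p$ of $\Omega$. By (i), $v\le r+1$. By (ii), at most one fibre of $F|\Omega$ is a singleton, so $|\Omega|-1\le2r$.

Partition $\Omega$ into *cells*, putting two points in the same cell if they have the same $t$ and the same value of $F$. Let $b$ be the number of cells. Since $b\ge|F(\Omega)|$, we have $|\Omega|-b\le r$.

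Form the rooted tree whose nodes at level $j$ are the distinct tails $t_{>j}$ of points of $\Omega$. Its root is at level $N$. Its leaves are the distinct values of $t$, so there are at most $b$ leaves. The edges from a node at level $j$ to its children are labelled by the values of $t_j$. Call the node *busy* if one of these labels is nonzero.

By (iii), below each busy node at level $j$ there is a $j$-collision, and it lies in a single cell. That cell and $j$ determine the node. By $(*)$, a cell of $q$ points contains $j$-collisions for at most $q-1$ values of $j$. Therefore
$$\#\{\text{busy nodes}\}\le|\Omega|-b\le r.$$

Summing (number of children $-\,1$) over all nodes that are not leaves gives the number of leaves minus one. So the number of edges with nonzero label is at most $\#\{\text{busy nodes}\}+b-1$. It follows that
$$p\le|\Omega|-1\le2r.$$
Now (2) gives $mr\le\dim Y+2r+\ell(r+1)$. Since $m-\ell-2\ge1$, we get $r\le\dim Y+\ell\le k$. Each nonzero $I^N$-coordinate of $\omega$ gives a different busy node, so there are at most $k$ of them.

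**Step 3: eliminating the parameters.** For $0\le j\le N$ and $1\le i\le N$, define compact sets
$$\Gamma_j=\{(y,t_{>j},x,F(y,t,x)):(y,t,x)\in\Sigma_j\},$$
$$\Delta^i_j=\{(y,t_{>j},x,x'):(y,t,x,x')\text{ is an $i$-collision in }\Sigma_j,\text{ with }t_i=1\text{ if }i\le j\}.$$
Say that a sequence of sets *approaches* a compact set if every neighbourhood of the latter contains all but finitely many terms.

We construct, by induction on $j$, a sequence $f_\nu$ of controlled immersive families on $Z\times I^{N-j}$, all separating $C_0$, such that:

(a) the graphs of the $f_\nu$ approach $\Gamma_j$;

(b) for each $i\geq 1$, the sets of $i$-collisions of the $f_\nu$ approach $\Delta^i_j$;

(c) each $f_\nu|Z\times0$ is joined to $F_0$ by a controlled regular homotopy separating $C_0$.

For $j=0$, take $f_\nu=F$. Let $g_\nu(y,s,u,x)$ be the sequence for $j-1$, where $s=t_j$ and $u=t_{>j}$.

Choose compact neighbourhoods $Z_\nu$ of $Z$ so thin that the graphs of the $g_\nu$ over them still approach $\Gamma_{j-1}$. By (G), make $g_\nu$ generic over $Z_\nu$, with base $Y\times I^{N-j}$ and the single extra parameter $s$. Sufficiently small perturbations preserve (a)–(c). By Lemma 2.2, the classes in $Z_\nu\times I^{N-j}$ have at most $n_1$ elements.

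Let $B_\nu$ be the compact union of those classes that contain a point of a $j$-collision of $g_\nu$, for any value of $s$. Every accumulation point $(y,u,x)$ of the sets $B_\nu$ is $j$-active. Indeed, after passing to a subsequence, the chains of links and the collisions converge. By (a) and (b), their limits are $j$-links and a $j$-collision in $\Sigma_{j-1}$.

By Lemma 2.3, choose $\phi_\nu(y,u,x)\in I$ constant on classes, equal to $1$ on $B_\nu$, and zero outside the $1/\nu$-neighbourhood of $B_\nu$. Put $f_\nu=g_\nu^{\phi_\nu}$. Apply (S) to $\lambda\phi_\nu$ for $\lambda\in I$. It shows that $f_\nu$ is immersive, separates $C_0$ and satisfies (c). Control is preserved because $W$ does not depend on $s$.

To prove (a), take points on the graphs of the $f_\nu$ and record also the values of $\phi_\nu$. A subsequence converges to a point of $\Gamma_{j-1}$, which comes from some $(y,t,x)\in\Sigma_{j-1}$. If $t_j\ne0$, then $(y,t_{>j},x)$ is an accumulation point of the $B_\nu$, and so is $j$-active. In either case $(y,t,x)\in\Sigma_j$.

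To prove (b), note that by (S) an $i$-collision of $f_\nu$ is an $i$-collision of $g_\nu$ at the common value of $\phi_\nu$. If $i=j$, this value is $1$. A subsequence of such collisions converges to a point of $\Delta^i_{j-1}$, which comes from an $i$-collision in $\Sigma_{j-1}$. As in the proof of (a), both its points lie in $\Sigma_j$. Moreover $t_j=1$ if $i=j$. This completes the induction.

By Step 2, a point of $\Delta^i_N$ would give an $i$-collision of $F$ with $t\in Q_k$ and $t_i=1$. There are none. So for $j=N$ and large $\nu$, the family $f_\nu$ separates every $C_i$. ∎

Let $X\subset L$ be compact. A *$c$-cover* of $X$ is a finite cover $(A_i)_{i\in J}$ by nonempty compact subsets, with $J$ partitioned into $c$ colours such that sets of the same colour are disjoint. There are arbitrarily fine $(\ell+1)$-covers whose relative interiors still cover $X$ [Os].

For $t\in I^J$, put $A_t=\bigcup_{t_i=1}A_i$. Given a compact set $Y_0\subset Y$, put
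$$Z[k]=\{(y,t,x)\in Y\times Q_k(J)\times X:\ y\in Y_0\text{ or }x\in A_t\}.$$

**Theorem 3.3 (Gluing).** *For all $d,c,k$ there is an integer $K=K(d,c,k)>k$, depending otherwise only on $\ell$, with the following property. Suppose that $\dim Y\le d$, that $(A_i)$ is a $c$-cover of $X$, and that $F$ is a controlled injective family on $Z[K]$. Then there are a controlled injective family $f$ on $Y\times X$ and a controlled isotopy on $Z[k]$ from $F$ to $(y,t,x)\mapsto f(y,x)$.*

It is essential that $K$ does not depend on how fine the cover is.

*Proof.* Put $Y'=Y\times Q_k$, so that $Z[k]\subset Y'\times X$. It suffices to find a controlled injective family $f'$ on $Y'\times X$ together with a controlled isotopy from $F$ to $f'$ on $Z[k]$. We then finish with the isotopy $f'(y,\lambda t,x)$, $\lambda\in I$.

Consider triples $\gamma=(a,\alpha,\alpha')$, where $1\le a\le2\ell+1$ and $\alpha,\alpha'$ are colours. For each $\gamma$ introduce two variables $s_\gamma,s'_\gamma\in I^J$, supported on the colours $\alpha$ and $\alpha'$ respectively. List all these variables in some order. Allow the $j$-th to have at most
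$$k_j=d+k+\ell+k_1+\dots+k_{j-1}$$
nonzero coordinates. Let $\Pi$ be the product of their domains, and put $K=k+\sum_jk_j+c$.

For $w\in Y'\times\Pi$, let $y$ be its $Y$-coordinate. Let $t(w)\in Q_{K-c}$ be the coordinatewise maximum of its $Q_k$-coordinate and all the new variables. We write $\vee$ for such maxima. Put
$$Z_1=\{(w,x)\in Y'\times\Pi\times X:\ y\in Y_0\text{ or }x\in A_{t(w)}\}.$$

**Extension to an immersive family.** Choose a map $\beta:L\to Q_c$ with $\beta_i=1$ on $A_i$, and a PL retraction $\pi:I^J\to Q_c$. The formula
$$F'(w,t',x)=F(y,\ t(w)\vee\pi(t'),\ x)$$
defines a controlled immersive family near the union of $Z_1\times I^J$ and the graph of $\beta$ over $Y'\times\Pi\times X$.

Let $\chi$ be a function with values in $I$ that is $0$ near $Z_1$ and $1$ outside a sufficiently thin neighbourhood of $Z_1$. Then $F'$ is controlled and immersive on the graph of $\tau=\chi\beta$. Lemma 3.1 gives a controlled immersive family $G$ on $Y'\times\Pi\times X$. On $Z_1$, it is joined to $F(y,t(w),x)$ by a controlled isotopy.

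**Elimination of the variables.** For some $\eta>0$, the family $G$ separates the following sets of pairs:

* the set $C$ of all pairs with $|x-x'|\le\eta$ and all pairs in $Z[k]$;
* for each $\gamma=(a,\alpha,\alpha')$, the set $C_\gamma$ of pairs with $x_a-x'_a\ge\eta$, $x\in A_{s_\gamma}$ and $x'\in A_{s'_\gamma}$.

Eliminate the variables from last to first, using Proposition 3.2. When the $j$-th is eliminated, the remaining parameter space has dimension at most $k_j-\ell$, as required.

Suppose the variable is $s_\gamma$. Let $C_0$ be the union of $C$ and the current sets $C_{\gamma'}$ with $\gamma'\ne\gamma$. For each index $i$ of colour $\alpha$, let $C_i$ be the current $C_\gamma$ with the condition $x\in A_{s_\gamma}$ replaced by $x\in A_i$.

Condition $(*)$ holds. Each point of a finite set $\Lambda$ lies in at most one of these $A_i$, and a point of $\Lambda$ with least $a$-coordinate cannot be the first point of such a pair.

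The result is a family without the variable $s_\gamma$. It separates $C_0$, and also the set obtained from $C_\gamma$ by replacing $A_{s_\gamma}$ with the union of all the sets of colour $\alpha$. This set is the new $C_\gamma$. A variable $s'_\gamma$ is treated symmetrically.

At the end we have a family $f'$ on $Y'\times X$. Up to order, every pair lies in $C$ or in one of the final sets $C_\gamma$, so $f'$ is injective. Restrict each homotopy from Proposition 3.2 to the value $0$ of the remaining new variables. These homotopies separate $C$, so they concatenate to give the required isotopy on $Z[k]$. ∎

Our inputs to Theorem 3.3 will have the following form. Put $Q_K^S=\{t\in Q_K:t_i=1\text{ for }i\in S\}$. Let $U_S\supset\bigcup_{i\in S}A_i$ be open sets, increasing in $S$, for $|S|\le K$. A *coherent system* is a compatible collection of fibrewise injective maps $Y\times Q^S_K\times U_S\to M$.

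Precomposing with $\theta(t)_i=\min(1,2t_i)$ makes a coherent system defined on a neighbourhood of $\{x\in A_t\}$, so that it becomes an injective family there. The linear homotopy from $\theta$ to the identity preserves each $Q^S_K$. We make this adjustment without further comment.

## 4. Approximation in Euclidean space

A *multidisc* is a finite disjoint union of Euclidean spaces. A *box* in $\mathbb R^\ell$ is a product of bounded open intervals. We write $\mathrm{Emb}^{pl}$ for the Kan complex of locally flat PL families, and $\mathrm{Conf}_n$ for ordered configuration spaces. We use two known facts.

**(C1)** For $m-\ell\ge3$, the map $\mathrm{Emb}^{pl}(\mathbb R^\ell,\mathbb R^m)\to P(\mathbb R^\ell,\mathbb R^m)$ is a weak equivalence. This is [BW2, Theorem 1.1 and Remark 1.2]. The case $(1,4)$ is due to Salvatore–Turchin [ST].

**(C2)** (Locality, [BW1, §3].) If a configuration $z$ lies in an open set $V\subset M$, then $\mathsf{con}(V)_{/z}\to\mathsf{con}(M)_{/z}$ is an equivalence. If $V=V_1\sqcup\dots\sqcup V_n$ is a multidisc with one point of $z$ in each component, then $z$ is terminal in $\mathsf{con}(V)$. In that case $\mathsf{con}(V)\simeq\prod_i\mathsf{con}(V_i)$ over $\mathsf{Fin}_{/\underline n}\simeq\mathsf{Fin}^n$.

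**Lemma 4.1.** *Let $U$ be an $\ell$-dimensional multidisc with $n$ components, and let $V$ be an $m$-manifold. Evaluation at the centres maps $\mathrm{Inj}(U,V)$ and $P(U,V)$ to $\mathrm{Conf}_n(V)$. The induced map of homotopy fibres is the $n$-th power of $\mathrm{Inj}(\mathbb R^\ell,\mathbb R^m)\to P(\mathbb R^\ell,\mathbb R^m)$.*

*The same holds with $\mathrm{Emb}^{pl}$ in place of $\mathrm{Inj}$ if $U$ is a disjoint union of boxes and $V\subset\mathbb R^m$ is open. In that case $\mathrm{Emb}^{pl}(U,V)\to P(U,V)$ is a weak equivalence.*

*Proof.* Let $z\in\mathrm{Conf}_n(V)$, and choose disjoint standard Euclidean neighbourhoods $V_i$ of its points. For spaces of injections, evaluation is a fibration. Shrinking the components $U_i$ identifies its fibre with the product of the spaces of injections $U_i\to V_i$.

For $P$, the configuration of centres is terminal in $\mathsf{con}(U)$. By (C2), the fibre is therefore the space of maps $\prod\mathsf{con}(U_i)\to\prod\mathsf{con}(V_i)$ over $\mathsf{Fin}^n$. Morphisms of $\mathsf{con}(V_i)$ over bijections are invertible. So the $i$-th component of such a map inverts all morphisms in the factors $\mathsf{con}(U_j)$ with $j\ne i$. These factors have terminal objects, so the fibre is $\prod P(U_i,V_i)$.

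The identifications are compatible, and the last assertion follows from (C1). ∎

In the next two propositions, $Y$ is a compact polyhedron, $X\subset\mathbb R^\ell$ is a closed cube, and $e:Y\times\mathbb R^\ell\to\mathbb R^m$ is any continuous fibrewise injective map.

**Proposition 4.2.** *There is a continuous path $e_u$, $u\in[0,\infty]$, of fibrewise injective maps $Y\times X\to\mathbb R^m$ with $e_\infty=e$, which is semialgebraic on $Y\times[0,R]\times X$ for each finite $R$. Moreover, the restriction of $e$ to some box is isotopic to a family in $\mathrm{Emb}^{pl}$.*

*Proof.* Put $d=\dim Y$, $c=\ell+1$, $k=K(d+1,c,0)$ and $K=K(d,2c,k)$. For each $n\ge1$ choose a $c$-cover $(A_i)_{i\in J_n}$ of $X$, and boxes $U_i\supset A_i$ of diameter less than $1/n$.

For a finite set $S$ of indices, start with the boxes $U_i$, $i\in S$. Repeatedly replace two intersecting boxes by the smallest box containing both. The result $U_S$ is the smallest disjoint union of boxes containing these $U_i$, so it increases with $S$. It has at most $|S|$ components, each of diameter at most $\sum_{i\in S}\operatorname{diam}U_i$.

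**A coherent PL system close to $e$.** Form the telescope
$$\mathcal T=\bigcup_{n\ge1}\Big(Y\times\{n\}\times Q_K(J_n\sqcup J_{n+1})\ \cup\ Y\times[n,n+1]\times Q_K(J_{n+1})\Big).$$
Triangulate it, subdividing its product cells, so that simplices over $[n,\infty)$ project to sets of diameter less than $1/n$ in $Y$. Order the vertices.

For a simplex $\sigma$, let $n(\sigma)$ be the largest integer $n$ such that $\sigma$ lies over $[n,\infty)$. Put
$$S_-(\sigma)=\{i:t_i\equiv1\text{ on }\sigma\},\qquad S_+(\sigma)=\{i:t_i\not\equiv0\text{ on }\sigma\}.$$
Let $V_\sigma$ be the open $1/n(\sigma)$-neighbourhood of $e(\mathrm{pr}_Y\sigma\times U_{S_+(\sigma)})$. It is a union of at most $K$ connected sets, whose diameters tend uniformly to $0$ as $n(\sigma)\to\infty$. So there is a decreasing sequence $\delta_n\to0$ such that the components of $V_\sigma$ have diameter less than $\delta_{n(\sigma)}$.

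As $\sigma$ grows, $U_{S_-(\sigma)}$ shrinks and $V_\sigma$ grows. We therefore have maps of diagrams on the face poset of $\mathcal T$:
$$\Delta^\sigma\xrightarrow{\ e\ }P(U_{S_-(\sigma)},V_\sigma)\xleftarrow{\ \simeq\ }\mathrm{Emb}^{pl}(U_{S_-(\sigma)},V_\sigma).$$
The equivalence is Lemma 4.1. The left diagram is projectively cofibrant and the right one is objectwise Kan. So $e$ lifts, up to homotopy, to a natural map into the right diagram.

This lift gives a coherent system $F$ of PL embeddings over $\mathcal T$. On each simplex, $F$ and $e$ induce the same map $\pi_0U_{S_-(\sigma)}\to\pi_0V_\sigma$. Hence $|F-e|<\delta_n$ over $[n,\infty)$.

**Gluing.** Work in setting (sa), with control $|z-e(y,x)|<\delta_n$. Apply Theorem 3.3 to $F$ over $Y\times\{n\}$, with the $2c$-cover indexed by $J_n\sqcup J_{n+1}$ and with $Y_0=\emptyset$. We get a semialgebraic injective family $f_n$ on $Y\times X$, and a controlled isotopy from $F$ to $f_n$ on $Z[k]$.

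Now use only the cover indexed by $J_{n+1}$. Concatenate the isotopy from $f_n$ to $F$, the system $F$ over $[n,n+1]$, and the isotopy from $F$ to $f_{n+1}$. Make the result stationary near both ends. It is a controlled injective family on the set $Z[k]$ for the parameter space $Y\times I$ and its subset $Y\times\partial I$.

Since $k=K(d+1,c,0)$, Theorem 3.3 gives a controlled injective family on $Y\times I\times X$. Its ends are joined to $f_n$ and $f_{n+1}$ by controlled isotopies. So $f_n$ and $f_{n+1}$ are joined by a semialgebraic isotopy within $\delta_n$ of $e$. Concatenating over all $n$ gives $e_u$.

For the last assertion, $e$ is isotopic to $f_1$ on $\operatorname{int}X$. Restrict the isotopy between $F$ and $f_1$ to a vertex of $Q_k$ with just one nonzero coordinate $i$, where $A_i$ meets $\operatorname{int}X$. This joins $f_1$ to a PL family near $A_i$. ∎

**Corollary 4.3.** *For each $\ell$-dimensional multidisc $U$ and each $m$-manifold $M$, the map $\mathrm{Inj}(U,M)\to P(U,M)$ is a weak equivalence.*

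*Proof.* By Lemma 4.1 we may take $U=\mathbb R^\ell$ and $M=\mathbb R^m$. By (C1), the inclusion $\mathrm{Emb}^{pl}\to\mathrm{Inj}$ has a left homotopy inverse. Restriction to a box is an equivalence on both spaces. So by Proposition 4.2, every map from a compact polyhedron to $\mathrm{Inj}$ is freely homotopic to a map into $\mathrm{Emb}^{pl}$.

It follows that the inclusion is bijective on $\pi_0$, and that any map from a sphere killed by the left inverse is null-homotopic. Hence the inclusion is a weak equivalence, and (C1) finishes the proof. ∎

**Proposition 4.4.** *Let $O$ be a semialgebraic open set with closure in $Y\times\operatorname{int}X$. There is an arbitrarily small path of fibrewise injective maps $Y\times X\to\mathbb R^m$, starting at $e$ and stationary outside $O$, that ends at a map which is locally semialgebraic on $O$.*

*Proof.* Put $n_0=\dim Y+\ell+1$, and take $e_u$ from Proposition 4.2. We first make it $2n_0$-generic on every $Y\times[0,R]\times X$, with $u$ as the extra parameter.

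Choose a locally finite PL partition of unity $(b_j)$ on $[0,\infty)$ with compact supports. Add to $e_u$ the term
$$\sum_jb_j(u)\,g_j(u,e_u(y,x)),$$
where the $g_j$ are polynomial maps of degree less than $2n_0$. Let each $g_j$ range in a ball so small that the added term is a $\frac12$-Lipschitz function of $e_u(y,x)$ and tends to $0$ as $u\to\infty$. This preserves injectivity and convergence. The dimension count of Lemma 2.1 shows that for each $R$ the non-generic choices have measure zero in the product of these balls. So one choice works for all $R$.

On $Y\times I\times X$ define $\rho=1+1/\mathrm{dist}$, where $\mathrm{dist}$ is the distance to the complement of $\{(y,s,x):(y,x)\in O,\ s>0\}$. This function is continuous with values in $[1,\infty]$, and semialgebraic where finite. By compactness, for each $j\ge1$ there is $\epsilon_j>0$ such that $|e(y,x)-e(y,x')|>2\epsilon_j$ whenever
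$$\rho(y,s,x)\le j+1\quad\text{and}\quad\rho(y,s,x')\ge\rho(y,s,x)+1/n_0.$$
Discard an initial segment of the path $e_u$ and reparametrize it piecewise linearly. We can thus make the whole path as close to $e$ as we wish, with $|e_u-e|<\epsilon_j$ for $u\ge j-1$.

Call $u$ *allowed* at a point if $|u-\rho|\le1$ there. Where $\rho=\infty$, allow only $u=\infty$. Link $(y,s,x)$ and $(y,s,x')$ if $e_u(y,x)=e_{u'}(y,x')$ for allowed $u$ and $u'$. By construction, the values of $\rho$ at linked points are both infinite or differ by less than $1/n_0$. By Lemma 2.2, $\rho$ varies by less than $1$ on each class in $\{\rho<\infty\}$.

Apply Lemma 2.3(a) on the compact set $\{\rho\le j+3\}$, and extend by $1$. This gives a semialgebraic function $\phi_j$ that is constant on classes, zero on $\{\rho\le j\}$ and one on $\{\rho\ge j+1\}$. The sum $\phi=\sum_{j\ge0}\phi_j$ satisfies $\lfloor\rho\rfloor\le\phi\le\lceil\rho\rceil$, so it is allowed everywhere. It is continuous with values in $[1,\infty]$, and locally semialgebraic where finite. By (S), the required path is
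$$s\longmapsto\big((y,x)\mapsto e_{\phi(y,s,x)}(y,x)\big).\qquad∎$$

## 5. General position in topological manifolds

Let $\mathcal E$ be a completely metrizable space. Call $\mathcal R\subset\mathcal E$ *reachable* if every neighbourhood of every $g\in\mathcal E$ contains a path from $g$ to a point of $\mathcal R$.

A countable intersection of open reachable sets $\mathcal R_j$ is reachable. To see this, follow the proof of Baire's theorem. Choose open sets $N_j$ with diameters tending to zero and with $\overline N_{j+1}\subset N_j\cap\mathcal R_j$, together with a path in each $N_j$ ending in $N_{j+1}$. Then concatenate the paths.

**Proposition 5.1.** *Property (G) holds in setting (top).*

*Proof.* Let $f$ be immersive on a compact neighbourhood $Z^+$ of $Z$. Enlarge $C$ to contain all pairs in $Z^+$ with $|x-x'|\le\eta$, for a suitable $\eta>0$. Let $\mathcal E$ be the space of maps $Z^+\to M$ separating $C$. It is a $G_\delta$ in the space of all maps, and hence completely metrizable. Its paths are regular homotopies on $Z$.

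**Local modification.** Let $g\in\mathcal E$, and let $(w,x)$ be an interior point of $Z^+$, with $w\in Y\times I^N$. Choose a compact polyhedral neighbourhood $Y_1$ of $w$, a chart $\mathbb R^\ell\subset L$ at $x$ of diameter less than $\eta$, and a chart $\mathbb R^m\subset M$. Arrange that the closure of $Y_1\times\mathbb R^\ell$ lies in $Z^+$ and is mapped by $g$ into $\mathbb R^m$. Let $O$ be a semialgebraic open set with compact closure in $\operatorname{int}Y_1\times\mathbb R^\ell$.

Apply Proposition 4.4 with a large cube $X$, and extend the path by $g$. If the path is small enough, it stays in $\mathcal E$. Indeed, pairs inside $X$ remain separated, and pairs outside $O$ are unchanged. The pairs of $C$ with one point in $\overline O$ and the other outside $\operatorname{int}X$ form a compact set that misses the diagonal.

So $g$, and any map near $g$, can be made locally semialgebraic on $O$ by an arbitrarily small path in $\mathcal E$.

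**Removing solutions.** The configurations of a forbidden pattern form a $\sigma$-compact space. For a compact set $\mathcal K$ of them, the maps with no solution in $\mathcal K$ form an open subset of $\mathcal E$. It suffices to show that this subset is reachable.

Given $g$, cover its solutions in $\mathcal K$ by the interiors of finitely many small compact sets $\mathcal K'$. On each $\mathcal K'$, the $q$ points should stay in disjoint sets $O_1,\dots,O_q$ as above. Use a common source chart for points with the same $L$-variable, and a common target chart for points in the same block. Small changes create no solutions in a compact set that has none. So we may treat the sets $\mathcal K'$ one at a time.

Make the map locally semialgebraic on all the $O_i$. The differences of its values within the blocks define a map $\mathcal K'\to\mathbb R^{mr}$. Its image lies in a semialgebraic set of dimension at most $\dim Y+p+\ell v<mr$, so it is nowhere dense.

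On $O_i$, add $h_iz_i$ in the target chart, where $z_i\in\mathbb R^m$ is small. Here $h_i$ is a Lipschitz function of $(w,g(w,x))$ on $Y_1\times X$, with support in $O_i$, equal to $1$ on the range of the $i$-th point. It exists because $(w,x)\mapsto(w,g(w,x))$ embeds $Y_1\times X$. As in Lemma 2.1, this change is realized by a small path in $\mathcal E$. It translates the difference map by an arbitrary small vector, so a suitable choice removes all solutions in $\mathcal K'$. ∎

Theorem 3.3 now holds for continuous families in arbitrary topological manifolds.

## 6. Convergence

Fix $M$ and write $E(U)=\mathrm{Inj}(U,M)$. Let $\mathrm{Disc}_k$ be the simplicial category of $\ell$-dimensional multidiscs with at most $k$ components, and open embeddings. The stages of the embedding calculus tower are
$$T_kE(U)=\mathbb R\mathrm{Map}_{\mathrm{PSh}(\mathrm{Disc}_k)}(\mathrm{Emb}(-,U),E),\qquad T_\infty E=\operatorname{holim}_kT_kE.$$
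The tower for $\mathrm{Emb}^t(-,M)$ is defined in the same way. These functors invert isotopy equivalences, and $E(U)\simeq T_kE(U)$ for $U\in\mathrm{Disc}_k$. We recall the standard descent property.

**Lemma 6.1.** *Let $k\le\infty$. Let $(O_S)$ be an increasing family of open subsets of an $\ell$-manifold $U$, indexed by a poset. Suppose that the subposet $\{S:\Lambda\subset O_S\}$ is contractible for every finite $\Lambda\subset U$ with at most $k$ points. Then $T_kE(U)\simeq\operatorname{holim}_ST_kE(O_S)$. If $k=\infty$, then also $P(U,M)\simeq\operatorname{holim}_SP(O_S,M)$.*

*Proof.* By the Seifert–van Kampen theorem of [Lu, Theorem A.3.1], $\operatorname{hocolim}_S\mathrm{Conf}_j(O_S)\simeq\mathrm{Conf}_j(U)$ for finite $j\le k$. The space $\mathrm{Emb}(\sqcup_j\mathbb R^\ell,O_S)$ is the homotopy pullback of $\mathrm{Emb}(\sqcup_j\mathbb R^\ell,U)$ along $\mathrm{Conf}_j(O_S)\to\mathrm{Conf}_j(U)$. By (C2), the analogous statement holds in each simplicial degree of $\mathsf{con}$, using the ultimate target.

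Homotopy colimits of spaces are stable under pullback. So $\mathrm{Emb}(-,U)$ on $\mathrm{Disc}_k$, and $\mathsf{con}(U)$ if $k=\infty$, are the homotopy colimits of the corresponding objects for the $O_S$. Mapping out of them gives the result. ∎

**Theorem 6.2.** *If $L$ is the interior of a compact manifold, then $E(L)\to T_\infty E(L)$ and $E(L)\to P(L,M)$ are weak equivalences.*

*Proof.* The multidiscs in $L$ that contain a given finite set form a codirected poset. Lemma 6.1 and Corollary 4.3 therefore give equivalences under $E(L)$,
$$T_\infty E(L)\simeq\operatorname{holim}_UE(U)\simeq\operatorname{holim}_UP(U,M)\simeq P(L,M),$$
where $U$ runs over the multidiscs in $L$. So it suffices to treat the first map.

Using a collar, choose a compact set $X\subset L$ whose interior $L'$ includes into $L$ by an isotopy equivalence. Fix $d,k\ge0$. Put $c=\ell+1$ and $K=K(d,c,ck)$.

**Choice of a cover.** For each $\epsilon>0$ there is $\delta>0$ with the following property. The $\delta$-neighbourhood of any set of $j\le K$ points of $X$ lies in a multidisc with at most $j$ components, which in turn lies in the $\epsilon$-neighbourhood of that set. This follows from compactness of $X^j$.

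Choose $\epsilon_K>\dots>\epsilon_0>0$ so that each consecutive pair has this property. Choose a $c$-cover $(A_i)_{i\in J}$ of $X$, of mesh less than $\epsilon_0$, whose relative interiors cover $X$. Pick $a_i\in A_i$.

For $1\le|S|\le K$, choose a multidisc $U_S$ with at most $|S|$ components between the $\epsilon_{|S|-1}$-neighbourhood and the $\epsilon_{|S|}$-neighbourhood of $\{a_i:i\in S\}$. Put $U_\emptyset=\emptyset$. Then $U_S$ increases with $S$ and contains $A_i$ for $i\in S$.

For $|S|\le ck$, put $O_S=L'\cap\bigcup_{i\in S}\operatorname{int}A_i$. This family satisfies the hypothesis of Lemma 6.1 for $L'$ and $k$. Indeed, if $|\Lambda|\le k$, then the set $J_\Lambda$ of indices $i$ with $A_i\cap\Lambda\neq\emptyset$ has at most $ck$ elements. The zigzag $S\supset S\cap J_\Lambda\subset J_\Lambda$ contracts the relevant poset.

**A factorization.** Put
$$H=\operatorname{holim}_{|S|\le K}E(U_S),\qquad H'=\operatorname{holim}_{|S|\le ck}E(O_S).$$
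The natural map $T_KE(L)\to T_kE(L')$ factors, under $E(L)$, as
$$T_KE(L)\to\operatorname{holim}_{|S|\le K}T_KE(U_S)\simeq H\to H'\to\operatorname{holim}_{|S|\le ck}T_kE(O_S)\simeq T_kE(L').\tag{3}$$

The realization of the poset $\{S':S'\supset S,\ |S'|\le K\}$ is $Q^S_K$. So a map $Y\to H$ is exactly a coherent system over $Y$.

Let $Y$ be a $d$-ball and $Y_0=\partial Y$. Consider a map $Y\to H$ with a lift to $E(L)$ over $Y_0$. We may assume that the lift is defined over a collar. We then have an injective family on $Z[K]$.

Apply Theorem 3.3 in setting (top). The resulting isotopy on $Z[ck]$ is a homotopy of maps $Y\to H'$. Over $Y_0$ it lifts to $\mathrm{Map}(Q_{ck},E(L'))$, which is equivalent to $E(L')$. It ends at a map that factors through $E(L')$ on all of $Y$.

**Conclusion.** By (3), every lifting problem for a $d$-ball, relative to its boundary, against $E(L)\to T_KE(L)$ becomes solvable up to homotopy against $E(L)\to T_kE(L)$.

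Fix a point of $T_\infty E(L)$, and let $\Phi_k$ be the homotopy fibre of $E(L)\to T_kE(L)$ over its image. The case $d=0$ shows that each $\Phi_k$ is nonempty. For each $d\ge1$ and each $k$, we have found $K$ such that every map $S^{d-1}\to\Phi_K$ becomes null-homotopic in $\Phi_k$.

Thus the tower $(\Phi_k)$ has pro-trivial homotopy sets and groups. Its homotopy limit is nonempty, and is weakly contractible by the Milnor sequence. This limit is the homotopy fibre of $E(L)\to T_\infty E(L)$. ∎

## 7. Local flatness

Let $D=[-1,1]^\ell\subset\mathbb R^m\subset S^m$. Let $\mathcal H$ be the homeomorphism group of $S^m$, and $\mathcal H_0$ the subgroup fixing $D$ pointwise. Call an embedding $D\to S^m$ *flat* if it extends to an element of $\mathcal H$.

Radial extension to $\mathbb R^\ell$, followed by the product with the identity, defines a continuous extension homomorphism $\lambda:\mathrm{Homeo}(D)\to\mathcal H$. We need three classical facts.

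**(F1)** *For each $\epsilon>0$, every flat embedding sufficiently close to the inclusion extends to a homeomorphism within $\epsilon$ of the identity.* For $2\ell+2\le m$, which includes $(1,4)$, this is due to Gluck [Gl]. For $m\ge5$ it follows from the theorem that such an embedding can be made PL by an arbitrarily small ambient isotopy [BS], and the theorem that close PL embeddings differ by a small ambient isotopy [Ed]. See also [DV, Chapters 4 and 5].

**(F2)** *$\mathcal H_0$ is locally contractible.* The homeomorphism group of a finite complex is locally contractible [Si, Theorem 0]. Apply this to $S^m\cup_{D\times0}(D\times I)$. Its homeomorphisms preserve $S^m$ and $D$, by local dimension. Extension by the identity and the map $h\mapsto h|_{S^m}\circ\lambda(h|_D)^{-1}$ exhibit $\mathcal H_0$ as a retract of its homeomorphism group.

**(F3)** *Semialgebraic embeddings $D\to\mathbb R^m$ are flat.* Triangulate $S^m$ semialgebraically, with the image as a subcomplex. By the semialgebraic Hauptvermutung [SY], we get a PL ball in a PL sphere. In codimension at least three this pair is standard [Ze]. Finally, correct the parametrization using $\lambda$.

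The next lemma uses Michael's selection theorem in the manner of Dyer and Hamstrom [DH].

**Lemma 7.1.** *The flat embeddings form a $G_\delta$ in the space of maps $D\to S^m$. Every continuous family of flat embeddings parametrized by a compact polyhedron lifts locally to $\mathcal H$.*

*Proof.* By (F1) and homogeneity, restriction is an open map from $\mathcal H$ onto the space of flat embeddings. That space is therefore homeomorphic to $\mathcal H/\mathcal H_0$. It is Polish, and hence a $G_\delta$.

By (F2), the cosets of $\mathcal H_0$ form an equi-locally $n$-connected family of closed sets, for every $n$. Assigning to each parameter its coset of extensions is lower semicontinuous, since restriction is open. Michael's theorem [Mic, Theorem 1.2] gives local continuous selections for such an assignment on a finite-dimensional paracompact space. ∎

**Proposition 7.2.** *If $L$ is the interior of a compact manifold, then $\mathrm{Emb}^t(L,M)\to\mathrm{Inj}(L,M)$ is a weak equivalence.*

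*Proof.* Take $L'=\operatorname{int}X$ as in §6. Restriction from $L$ to $L'$ is an equivalence on both spaces. Let $f$ be a continuous family of injections of $L$ over a triangulated ball $Y$, locally flat over the simplices of $\partial Y$. It suffices to deform $f|Y\times L'$, relative to $\partial Y$, to a locally flat family.

Let $X^+$ be a compact neighbourhood of $X$. Cover $Y\times X$ by the interiors of finitely many products $Y_a\times D_a$. Here $Y_a$ is a compact polyhedron and $D_a$ is a cube in a source chart. Each product is chosen inside a set $\operatorname{int}Y_1\times\mathbb R^\ell$ with a target chart, as in the local modification of §5 for $Z^+=Y\times X^+$.

We can arrange that $f_y|D_a$ is flat in the target chart for all $y\in Y_a\cap\partial Y$. Indeed, on small cubes a locally flat family extends to open embeddings, and the generalized Schoenflies theorem applies.

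Let $\mathcal E$ be the space of fibrewise injective maps $Y\times X^+\to M$ that agree with $f$ over $\partial Y$ and satisfy the finitely many open conditions on the charts. It is completely metrizable.

For a compact set $Y'\subset Y_a\setminus\partial Y$, consider the maps $g\in\mathcal E$ such that $g_y|D_a$ is flat for all $y\in Y'$. They form a $G_\delta$, by Lemma 7.1 and compactness of $Y'$. This set is reachable. To see this, use the local modification of §5 to make $g$ semialgebraic near $Y'\times D_a$, with $O$ lying over the interior of $Y$, and apply (F3).

Countably many such sets $Y'$ exhaust each $Y_a\setminus\partial Y$. So a path in $\mathcal E$ joins $f$ to a map $g$ for which $g_y|D_a$ is flat for all $a$ and all $y\in Y_a$. The local lifts of Lemma 7.1 show that $g$ is a locally flat family on $L'$. ∎

**Proof of Theorems A and B.** Proposition 7.2 shows that the first map in (1) is a weak equivalence, and Theorem 6.2 shows that the second is. This proves Theorem A.

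Proposition 7.2 also applies to multidiscs. It therefore identifies the tower of $\mathrm{Emb}^t(-,M)$ with the tower of $E$. Theorem B now follows from Theorem 6.2. ∎
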